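\documentclass{article}
\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{Half-integral Seifert fibered surgeries on knots in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gordon conjectured that every Seifert fibered surgery on a hyperbolic knot in $S^3$ is integral. We study the half-integral case, with no restriction on the Seifert fibered space. Using Reidemeister torsion, we prove that if the $n+\frac12$ surgery is Seifert fibered, then an irreducible $SL_2(\C)$ character of the knot group is real as soon as one ratio, formed from the slopes $n$ and $n+1$, is real and nonzero. It follows that the $n$ and $n+1$ surgeries are both exceptional, that the knot has at most one half-integral Seifert fibered surgery, and that its non-integral detected boundary slopes exist and have a prescribed form. The conjecture itself is not settled here.
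\end{abstract}

\section{Introduction}

Let $K\subset S^3$ be a hyperbolic knot with exterior $M$. For a slope $\gamma$, write $M(\gamma)$ or $S^3_K(\gamma)$ for the result of Dehn surgery, and call $\gamma$ {\it exceptional} if this manifold is not hyperbolic. By geometrization, an exceptional surgery is reducible, toroidal or Seifert fibered. Gordon and Luecke proved that reducible surgeries are integral \cite{GL1}, and that the only non-integral toroidal surgeries are the half-integral ones found by Eudave-Mu\~noz \cite{EM,GL2}. The classification of non-integral exceptional surgeries would be completed by the following conjecture \cite[Conjecture~4.8]{Go}.

\begin{conj}\label{conj:Gordon}
If $K\subset S^3$ is hyperbolic and $S^3_K(\frac pq)$ is Seifert fibered, then $\frac pq$ is an integer.
\end{conj}

This is known when the surgery is a lens space \cite{CGLS} or a Haken manifold \cite{BZ2}, and when $|q|>8$ \cite{LM}. For spherical space forms, Boyer and Zhang \cite{BZ1} showed that $|q|\le2$. Li and Ni \cite{LN} then used correction terms to reduce the half-integral spherical case to ten slopes up to sign, and Ni and Zhang \cite{NZ} excluded two of them. Issa and McCoy \cite{IM} determined which Seifert fibered spaces arise from non-integral surgery when the central weight of the definite plumbing is not $-1$, $1$ or $2$. These last three papers apply only to particular Seifert fibered spaces. Our results apply to all of them.

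Fix an integer $n$, and let $\mu,\lambda\in\pi_1(\partial M)$ be the meridian and the longitude. Put
$$\delta=\mu^n\lambda,\qquad \delta'=\mu^{n+1}\lambda,\qquad \alpha=\delta\delta'.$$
These have slopes $n$, $n+1$ and $n+\frac12$. A boundary slope is {\it detected} if it comes from an ideal point of a curve in the $SL_2(\C)$ character variety, as recalled in Section~\ref{sect:Pre}.

We now state the main theorem.

\begin{thm}\label{thm:Main}
Let $K\subset S^3$ be a hyperbolic knot such that $S^3_K(n+\frac12)$ is Seifert fibered. Then the following hold.
\begin{enumerate}
\item Neither $S^3_K(n)$ nor $S^3_K(n+1)$ is hyperbolic.
\item Every non-integral detected boundary slope of $K$ has the form
\begin{equation}\label{eq:slopes}
n+\frac{k}{2k+1}\quad\text{or}\quad n+\frac{k+1}{2k+1},\qquad k\ge1,
\end{equation}
and is the slope of a connected essential surface with exactly two boundary components.
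\item At least one slope of the form (\ref{eq:slopes}) is detected by the canonical component of the character variety.
\item No other half-integral surgery on $K$ is Seifert fibered.
\end{enumerate}
\end{thm}

In particular, Conjecture~\ref{conj:Gordon} holds at half-integral slopes for amphichiral knots, for knots with no two consecutive exceptional integral slopes, and for knots with no boundary slope of odd denominator greater than $1$.

The two integral surgeries next to a half-integral toroidal surgery are Seifert fibered \cite{EM,GL2}. So Theorem~\ref{thm:Main}(1) shows that this feature of the known examples is shared by all half-integral exceptional surgeries.

\begin{cor}
If $n+\frac12$ is an exceptional slope of a hyperbolic knot in $S^3$, then so are $n$ and $n+1$.
\end{cor}

Behind Theorem~\ref{thm:Main} is a statement about the whole character variety. For a $2\times2$ matrix $A$, let $A^0=A-\frac12(\tr A)I$ be its traceless part.

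\begin{thm}\label{thm:Real}
Let $K$ be as in Theorem~\ref{thm:Main}, and let $\rho\co\pi_1(M)\to SL_2(\C)$ be irreducible. If $\rho(\delta')^0$ is a nonzero real multiple of $\rho(\delta)^0$, then $\tr\rho(g)$ is real for every $g\in\pi_1(M)$.
\end{thm}

To prove this, we study the equation $\rho(\delta')^0+r\rho(\delta)^0=0$ as $r$ varies. At $r=1$ its irreducible solutions are the irreducible representations of the Seifert fibered space. Their characters are real, and their adjoint Reidemeister torsions have a common sign. A suitably weighted sum of inverse torsions is a residue, so it stays bounded as $r$ moves. A bounded sum of positive terms has bounded terms, and this prevents two real solutions from colliding and leaving the real locus.

We borrow several ideas. The analysis of ideal points follows Culler, Gordon, Luecke and Shalen \cite{CGLS}. The torsion of a Seifert fibered space is computed as in Freed \cite{Fr}. Gang, Kim and Yoon \cite{GKY} treated sums of inverse adjoint torsions as global residues, for a different purpose. The closest earlier results are the following. In excluding the finite slopes $\frac{17}2$ and $\frac{23}2$, Ni and Zhang \cite[Proposition~4.1]{NZ} used character varieties to show that an auxiliary surgery is not hyperbolic. Dunfield \cite{Du} found a non-integral boundary slope near any nontrivial cyclic slope of a small hyperbolic knot, and Ishikawa, Mattman and Shimokawa \cite{IMS} related finite and Seifert slopes to nearby boundary slopes.

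We fall short of Conjecture~\ref{conj:Gordon}, even for half-integral slopes. The obstacle is that the pattern in Theorem~\ref{thm:Main} really occurs when $S^3$ is replaced by a lens space. On the $(-2,3,7)$ pretzel knot, $19$ is a lens space slope and $17$ is a Seifert slope \cite{BH}. The slopes $18$ and $\infty$ play the roles of $\delta$ and $\delta'$, and the boundary slope $16$ \cite{HO} plays the role of (\ref{eq:slopes}) with $k=1$. To finish, one must rule out this pattern by an argument that distinguishes $S^3$ from lens spaces.

Section~\ref{sect:Pre} collects what we need about characters, torsion and residues. In Section~\ref{sect:Strat} we reduce both theorems to Proposition~\ref{prop:Real}, which is proved in Section~\ref{sect:Real}.

\section{Preliminaries on character varieties and torsion}\label{sect:Pre}

Let $G=SL_2(\C)$, let $\g$ be its Lie algebra, and let $X(M)$ be the variety of characters of representations $\pi_1(M)\to G$. A representation is {\it non-abelian} if its image is. In that case $\Ad\rho$ has no nonzero invariants or coinvariants in $\g$. Also $\rho(\mu)\ne\pm I$, because $\mu$ normally generates $\pi_1(M)$.

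Every component of $X(M)$ containing an irreducible character has positive dimension \cite[Proposition~3.2.1]{CS}. Fix a lift to $G$ of the holonomy of $M$. The {\it canonical component} $C_0$ containing its character is a curve on which $\tr\rho(\mu)$ is not constant \cite[Proposition~1.1.1]{CGLS}.

Suppose that a reducible character comes from a non-abelian representation, or lies on a component containing an irreducible character. Then the square of an eigenvalue of $\mu$ is a root of the Alexander polynomial $\Delta_K$ \cite[Section~6]{CCGLS}. Thus there are finitely many such characters, and they satisfy $\tr\rho(\mu)\ne\pm2$ since $\Delta_K(1)=\pm1$.

Next we recall the theory of ideal points \cite{CS,CGLS,Sh}. Let $D\subset X(M)$ be an irreducible curve containing an irreducible character. By Tsen's theorem, its tautological representation can be defined over the function field $\C(D)$. An ideal point $P$ of $D$ gives an action of $\pi_1(M)$ on a tree $T$, without inversions or a global fixed vertex. The vertices are homothety classes of lattices over the valuation ring of $P$. There is a homomorphism
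$$\phi\co\pi_1(\partial M)\to\Z$$
such that $\tr\rho(\gamma)$ has a pole of order $|\phi(\gamma)|$ at $P$, where order $0$ means no pole. If $\phi=0$, then $\pi_1(\partial M)$ fixes a vertex. Otherwise $\pi_1(\partial M)$ preserves a line, on which $\gamma$ translates by $2\phi(\gamma)$. In this case $\ker\phi$ is a boundary slope, which we say is {\it detected} by $P$, and the eigenvalues of its generator tend to roots of unity at $P$ \cite[Section~5]{CCGLS}. The curve of reducible characters detects only the slope $0$.

\begin{lem}\label{lem:two}
If $\phi$ is onto and $\ker\phi$ is not the slope $0$, then $\ker\phi$ is the slope of a connected essential surface with two boundary components.
\end{lem}
\begin{proof}
Map each boundary plane of the universal cover $\widetilde M$ to its invariant line by an equivariant affine map, and extend equivariantly over $\widetilde M$. The dual surface, obtained from the preimage of the midpoints of edges, has two boundary curves. Make it incompressible by a homotopy supported in the interior. A boundary parallel annulus would lift to a strip joining two different lines in one boundary plane. No component has this form, since such lines map to different midpoints. Neither boundary curve is null-homologous in $M$, so they lie on the same component.
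\end{proof}

Consider a complex of vector spaces with volume forms
\begin{equation}\label{eq:complex}
0\to\g\xrightarrow{\ \iota\ }\g^d\xrightarrow{\ J\ }\g^d\xrightarrow{\ B\ }\g\to0,
\end{equation}
with $\iota$ injective and $B$ surjective. Its {\it torsion} is the determinant of $J\co\g^d/\iota(\g)\to\ker B$. It is nonzero exactly when the complex is acyclic.

Let $Y$ be a closed oriented $3$--manifold. Fix a simple homotopy equivalent CW complex with one $0$--cell and one $3$--cell, whose cells are ordered and oriented. For non-abelian $\rho$, the cochain complex with coefficients in $\Ad\rho$ has the form (\ref{eq:complex}). We denote its torsion by $\tau(Y,\rho)$. Up to inversion, this is the adjoint Reidemeister torsion. Changing the cell structure changes it by a sign independent of $\rho$ \cite{Tu}.

The next lemma is Freed's computation \cite{Fr}, with attention to the sign and to reducible representations.

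\begin{lem}\label{lem:Seifert}
Let $Y$ be Seifert fibered over $S^2(a_1,a_2,a_3)$, with $a_i\ge2$. For every non-abelian $\rho\co\pi_1(Y)\to G$, the character of $\rho$ is real, and $\tau(Y,\rho)$ is a nonzero real number whose sign does not depend on $\rho$.
\end{lem}
\begin{proof}
Write $Y=(\Sigma\times S^1)\cup V_1\cup V_2\cup V_3$, where $\Sigma$ is a pair of pants with boundary circles $c_i$, and $V_i$ is a solid torus with boundary $T_i=c_i\times S^1$. The fiber $h$ is central, so $\rho(h)=\pm I$. Hence each $\rho(c_i)$ has finite order. None of them is central, since $\rho$ is non-abelian. The character is determined by $\rho(h)$ and the three real numbers $\tr\rho(c_i)$ through polynomials with integer coefficients, so it is real.

Let $e_i\in\g$ span the fixed line of $\Ad\rho(c_i)$. With coefficients in $\Ad\rho$, the homology groups of $T_i$ and $V_i$ are the ordinary ones tensored with $\C e_i$, and we use the corresponding bases. We have $H_0(\Sigma)=H_2(\Sigma,\partial\Sigma)=0$. So the classes $e_i\otimes c_i$ form a basis of the three-dimensional space $H_1(\Sigma)$. It follows that $\Sigma\times S^1$ has homology only in degrees $1$ and $2$, with bases $e_i\otimes c_i$ and $e_i\otimes T_i$.

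The chain complex of $\Sigma\times S^1$ is the sum of that of $\Sigma$ and its shift by one degree. Its torsion in these bases is therefore $\pm1$, and the same holds for $T_i$. The core of $V_i$ acts on $\g$ with eigenvalues $1,\zeta_i,\zeta_i^{-1}$, where $\zeta_i\ne1$ is a root of unity. So $V_i$ has torsion $\pm|1-\zeta_i|^{\pm2}$.

The Mayer--Vietoris map from $\bigoplus H_*(T_i)$ to $H_*(\Sigma\times S^1)\oplus\bigoplus H_*(V_i)$ is given by integer matrices independent of $\rho$. It is the identity up to sign in degrees $0$ and $2$. In degree $1$ it has determinant $\pm a_1a_2a_3$, because $e_i\otimes h$ vanishes in $\Sigma\times S^1$ and is $\pm a_i$ times the generator in $V_i$. Thus $Y$ is acyclic, and its torsion is real.

All the signs above, and the sign in the gluing formula for torsion, depend only on the cell structures and on the dimensions of the chain and homology groups \cite[Section~3]{Tu}. These do not depend on $\rho$.
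\end{proof}

Finally, we need the continuity of residues. The zero set below is allowed to have positive dimension.

\begin{lem}\label{lem:residue}
Let $U$ be a compact domain with smooth boundary in a complex $m$--manifold $\mathcal N$. Over a neighborhood of $U\times\{r_0\}$ in $\mathcal N\times\C$, let $\mathcal E$ be a holomorphic bundle of rank $m$, and let $s$ and $\psi$ be holomorphic sections of $\mathcal E$ and of $\Lambda^mT^*\mathcal N\otimes\det\mathcal E$. Suppose that $s_{r_0}$ has no zeros on $\partial U$. Then the sum
$$\sum_{z\in U,\ s_r(z)=0}\frac{\psi_r(z)}{\det ds_r(z)}$$
is bounded as $r\to r_0$ through values for which all zeros of $s_r$ in $U$ are nondegenerate.
\end{lem}
\begin{proof}
Choose a Hermitian metric and put $\sigma=\langle\,\cdot\,,s_r\rangle/|s_r|^2$, a section of $\mathcal E^*$ away from the zeros. Since $\sigma(s_r)=1$, the form $\bar\partial\sigma$ annihilates $s_r$, so $(\bar\partial\sigma)^m=0$. Hence the $(m,m-1)$--form $\langle\psi_r,\sigma\wedge(\bar\partial\sigma)^{m-1}\rangle$ is closed. By Stokes' theorem and the Bochner--Martinelli formula \cite[Chapter~5]{GH}, its integral over $\partial U$ is a universal nonzero multiple of the sum. That integral is continuous in $r$.
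\end{proof}

\section{The strategy of our proof}\label{sect:Strat}

From now on, $K$ is hyperbolic and $Y=M(\alpha)$ is Seifert fibered. The order of $H_1(Y)$ is odd. By \cite{GL1,CGLS,BZ2}, $Y$ is irreducible, is not a lens space, and contains no closed incompressible surface of positive genus. So $Y$ is fibered over $S^2$ with three exceptional fibers.

\begin{lem}\label{lem:notbdry}
Neither $\mu$ nor $\alpha$ is a boundary slope.
\end{lem}
\begin{proof}
By \cite[Theorem~2.0.3]{CGLS}, a boundary slope $\gamma$ satisfies one of the following: $M(\gamma)$ is Haken; $M(\gamma)$ is a connected sum of two lens spaces; some closed incompressible surface in $M$ stays incompressible in every filling at distance more than $1$ from $\gamma$; or $M$ has a planar fiber of slope $\gamma$. All four are impossible for $\mu$ and for $\alpha$, since $M(\mu)=S^3$, $M(\alpha)=Y$ and $\Delta(\mu,\alpha)=2$.
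\end{proof}

Let $\rho$ be a non-abelian representation of $\pi_1(M)$, and write
$$A=\rho(\delta),\quad A'=\rho(\delta'),\quad x=\tr A,\quad y=\tr A'.$$
The matrix $\rho(\mu)=A'A^{-1}$ is not central, so $A^0$ and $A'^0$ are multiples of $\rho(\mu)^0$, and they are not both zero. Define $R\in\C\cup\{\infty\}$ by
$$A'^0+R\,A^0=0.$$
This is a morphism from the set of irreducible characters to $\mathbb P^1$. When $R\ne\infty$, put $v=\frac12(Rx+y)$. Expanding $A'A^{-1}$ gives $\rho(\mu)^0=-vA^0$, so $v\ne0$. Since $4(A^0)^2=(x^2-4)I$, we have
\begin{gather}
y^2-4=R^2(x^2-4),\qquad (\tr\rho(\mu))^2-4=v^2(x^2-4),\label{eq:squares}\\
v^2-yv+1-R^2=0,\qquad v^2-Rxv+R^2-1=0.\label{eq:quadratic}
\end{gather}
If $R=1$, then $y=\pm x$, so $A'=A^{-1}$ or $A'=-A$. The second case would give $\rho(\mu)=-I$. Therefore
\begin{equation}\label{eq:R=1}
R=1\quad\Longrightarrow\quad\rho(\alpha)=I\ \text{ and }\ v=x.
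\end{equation}

\begin{prop}\label{prop:proper}
At an ideal point $P$ of any curve containing an irreducible character, $R(P)$ is $0$ or $\infty$.
\end{prop}
\begin{proof}
Suppose that $R(P)\in\C^*$. By (\ref{eq:squares}), $|\phi(\delta)|=|\phi(\delta')|$. If these are nonzero, then $\phi$ kills $\mu$ or $\alpha$, contradicting Lemma~\ref{lem:notbdry}. So $\phi=0$. Now $x$ and $y$ lie in the valuation ring of $P$ and $R$ is a unit there. Since $A'=\frac y2I-R(A-\frac x2I)$, the matrices $A$ and $A'$ preserve the same lattices. Thus
\begin{equation}\label{eq:fix}
\text{a vertex of $T$ fixed by $\delta$ or by $\delta'$ is fixed by all of $\pi_1(\partial M)$.}
\end{equation}

Consider the equivariant maps $\widetilde M\to T$ that send each boundary plane to a vertex. Choose one whose dual closed surface $S$ minimizes the sum of the squares of the genera of its components, and then the number of components. Then $S$ is nonempty and incompressible. It contains no sphere. It also contains no boundary parallel torus, as an innermost one could be removed by moving the image of the boundary to an adjacent vertex. We may assume that collars of the lifts of $S$ map across edges, and that the complementary regions map to vertices.

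Let $Q$ be the component of $M$ cut along $S$ that contains $\partial M$. Since $S$ compresses in $S^3$, the boundary of the filled manifold $Q(\mu)$ is compressible.

Any component $F$ of $S$ compresses in both $M(\mu)$ and $M(\alpha)$, necessarily on the side containing $\partial M$. These slopes have distance $2$. By Wu's theorem \cite{Wu} and \cite[Theorem~2.4.3]{CGLS}, there is an incompressible annulus from $F$ to $\partial M$ whose slope $\delta_0$ has distance at most $1$ from both $\mu$ and $\alpha$. Hence $\delta_0$ is $\delta$ or $\delta'$. After removing inessential intersections with $S$, we find a subannulus $\mathcal A\subset Q$ from $\partial M$ to some component $F'$ of $S$.

Let $Z$ be a regular neighborhood of $\partial M\cup\mathcal A\cup F'$ in $Q$, and let $F''$ be its frontier in $Q$. Then $F''$ is homeomorphic to $F'$. Base all fundamental groups using $\mathcal A$. The group $\pi_1(F')$ fixes an edge $e$ of $T$ and contains $\delta_0$. By (\ref{eq:fix}), $\pi_1(\partial M)$ also fixes $e$, and so does $\pi_1(Z)$. We may therefore change the equivariant map so that the corresponding lift of $Z$ goes to the other endpoint of $e$. The new dual surface is $S'=(S\setminus F')\cup F''$, and it is again minimal.

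Because $\Delta(\mu,\delta_0)=1$, the closure of $Q\setminus Z$ is homeomorphic to $Q(\mu)$. Its boundary is thus compressible, so $S'$ compresses in $M$. This contradicts minimality.
\end{proof}

It follows that for each $r\in\C^*$ only finitely many irreducible characters have $R=r$, since otherwise $R$ would equal $r$ on a curve. Let $C$ be the union of the components of $X(M)$ that contain an irreducible character with $R\in\C^*$. These components have positive dimension, so each is a curve on which $R$ is not constant. The holonomy of $M$ has $R\notin\R\cup\{\infty\}$, because $\delta$ and $\delta'$ act as independent translations. In particular $C_0\subset C$.

Let $\widetilde C$ be the disjoint union of the smooth projective models of the components of $C$. Then $R\co\widetilde C\to\mathbb P^1$ is a finite map, and every ideal point lies over $0$ or $\infty$. Complex conjugation of characters gives an antiholomorphic involution of $\widetilde C$. We call its fixed points {\it real}.

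\begin{prop}\label{prop:Real}
Every point of $\widetilde C$ over $\R\cup\{\infty\}$ is real, and $R$ is unramified there.
\end{prop}

We postpone the proof to Section~\ref{sect:Real}. Theorem~\ref{thm:Real} is an immediate consequence, since its hypothesis says that $R\in\R\setminus\{0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
(1) Suppose that $M(\delta)$ is hyperbolic. A lift of its holonomy gives an irreducible, non-real character $\chi\in X(M)$ with $A=I$, so $R(\chi)=\infty$. By Calabi--Weil rigidity, $\chi$ is isolated among the characters with $A^0=0$. A component of $X(M)$ through $\chi$ has positive dimension, so it contains nearby characters with $R\in\C^*$. Thus $\chi$ is the character of a point of $\widetilde C$ over $\infty$, and it is real by Proposition~\ref{prop:Real}. This is a contradiction. The same argument, with $R=0$, applies to $\delta'$.

\smallskip
(2) Let $P$ detect a non-integral slope. Then $\phi(\delta)$ and $\phi(\delta')$ are both nonzero, so $R$ is not identically $0$ or $\infty$ on the curve in question. Hence $P\in\widetilde C$. By Propositions~\ref{prop:proper} and~\ref{prop:Real}, $R$ has a simple zero or a simple pole at $P$. Now (\ref{eq:squares}) gives
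\begin{equation}\label{eq:pm1}
|\phi(\delta)|-|\phi(\delta')|=\pm1.
\end{equation}
If $\phi(\delta)$ and $\phi(\delta')$ have the same sign, then $\phi(\mu)=\pm1$ and the slope is integral. So they have opposite signs, and $\ker\phi$ is generated by $\delta^{k+1}\delta'^{\,k}$ or $\delta^k\delta'^{\,k+1}$ for some $k\ge1$. These are the slopes (\ref{eq:slopes}). By (\ref{eq:pm1}), $\phi$ is onto, so Lemma~\ref{lem:two} applies.

\smallskip
(3) Suppose that $\widetilde C_0$ detects no non-integral slope. The argument just given shows that, at any of its ideal points where $x$ and $y$ both have poles, (\ref{eq:pm1}) holds and $|\phi(\mu)|=1$. The function $v$ is holomorphic over $\C^*$. We examine it over $0$ and $\infty$.

Let $R(P)=0$. If $y(P)$ is finite, then $v(P)$ is finite by (\ref{eq:quadratic}). Otherwise $x$ has a pole of order at least $2$ while $\tr\rho(\mu)$ has a simple pole, so $v(P)=0$ by (\ref{eq:squares}).

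Let $R(P)=\infty$, and put $u=v/R$. If $x$ has a pole, then $y$ has a pole of order at least $2$. Since $(\tr\rho(\mu))^2-4=u^2(y^2-4)$, we get $u(P)=0$. If $x(P)$ is finite, then (\ref{eq:quadratic}) gives $u(P)^2-x(P)u(P)+1=0$, so $u(P)$ is a limiting eigenvalue of $\delta$. When $y(P)$ is finite, $x(P)=\pm2$ by (\ref{eq:squares}). When $y$ has a pole, $P$ detects $\delta$ and $u(P)$ is a root of unity. In all cases $|u(P)|\le1$.

Let $H=\{\im R>0\}\subset\widetilde C_0$, and consider the two harmonic functions
$$h_\pm=\im(R\pm v)$$
on $H$. By Proposition~\ref{prop:Real}, $\partial H$ consists of real points, where $R$ and $v$ take real values. So $h_\pm$ tends to $0$ at each boundary point not over $\infty$. At a point $P$ over $\infty$, use the local coordinate $z=-1/R$, whose imaginary part is positive on $H$. The function $u$ has real Taylor coefficients in $z$, and
$$h_\pm=(1\pm u(P))\frac{\im z}{|z|^2}+O(|z|).$$
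Since $|u(P)|\le1$, the lower limit of $h_\pm$ at $P$ is nonnegative. By the minimum principle, $h_\pm\ge0$ on $H$.

The curve $\widetilde C_0$ has real points, so it is preserved by conjugation. Thus $H$ contains a point whose character is that of the holonomy of $M$ or of its complex conjugate. There $x=2\varepsilon$ and $y=2\varepsilon'$ for some signs $\varepsilon,\varepsilon'$, so $v=\varepsilon R+\varepsilon'$. Hence one of $h_\pm$ vanishes at an interior point, and $v=\varepsilon R+\varepsilon'$ identically on $\widetilde C_0$. By (\ref{eq:quadratic}), $x$ is identically $2\varepsilon$. Then $\tr\rho(\mu)$ is constant on $C_0$ by (\ref{eq:squares}), a contradiction.

\smallskip
(4) If $S^3_K(n'+\frac12)$ is also Seifert fibered, then by (3) some slope strictly between $n'$ and $n'+1$ is detected. By (2), that slope lies between $n$ and $n+1$. So $n'=n$.
\end{proof}

\section{The case when $R$ is real}\label{sect:Real}

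In this section we prove Proposition~\ref{prop:Real}. We first write the condition $R=r$ as a system with as many equations as unknowns.

Build $M$ from a collar of $\partial M$ by attaching $1$--handles, $2$--handles and a single $3$--handle. This gives a presentation
$$\pi_1(M)=\langle g_1,\dots,g_d\mid[g_1,g_2],\,w_1,\dots,w_{d-1}\rangle,\qquad g_1=\delta,\quad g_2=\delta',$$
where $[g_1,g_2]=g_1g_2g_1^{-1}g_2^{-1}$ comes from the $2$--cell of $\partial M$. The $3$--cell runs once over this $2$--cell. Its attaching map is recorded by an identity in the free group $F_d$ of the form
\begin{equation}\label{eq:identity}
[g_1,g_2]=\prod_jh_jw_{i_j}^{\epsilon_j}h_j^{-1},\qquad\epsilon_j=\pm1.
\end{equation}

We now let $\rho$ denote any element of $\mathrm{Hom}(F_d,G)=G^d$, and keep the notation $A,A',x,y$. On the open set where each $\tr\rho(w_i)$ is close to $2$, define
$$s_r(\rho)=\big(A'^0+rA^0,\ \log\rho(w_1),\dots,\log\rho(w_{d-1})\big)\in\g^d,\qquad r\in\C^*.$$
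This map is equivariant under conjugation. If its first entry vanishes, then $A$ and $A'$ commute. So its non-abelian zeros are exactly the non-abelian representations of $\pi_1(M)$ with $R=r$.

These equations are not independent. For $\eta=(E,\xi_1,\dots,\xi_{d-1})\in\g^d$, put
$$\Phi(\rho,\eta)=\Big((AE-EA)A^{-1}A'^{-1}-\prod_j\rho(h_j)\exp(\epsilon_j\xi_{i_j})\rho(h_j)^{-1}\Big)^0.$$
Clearly $\Phi(\rho,0)=0$. When $E=A'^0+rA^0$, the first term inside the parentheses is $[A,A']-I$. So (\ref{eq:identity}) gives $\Phi(\rho,s_r(\rho))=0$. It follows that the linear map
$$B=\int_0^1D_\eta\Phi(\rho,\theta s_r(\rho))\,d\theta\ \co\ \g^d\to\g$$
satisfies $Bs_r(\rho)=0$. It is equivariant and holomorphic in $(\rho,r)$.

At a non-abelian zero of $s_r$, the restriction of $B$ to the variables $\xi_i$ is, up to sign, the last coboundary map of $(M,\partial M)$ with coefficients in $\Ad\rho$. Its cokernel is $H^3(M,\partial M;\Ad\rho)\cong H_0(M;\Ad\rho)=0$. So $B$ is onto. Trivialize the tangent bundle of $G^d$ by right translation, let $\iota$ be the derivative of conjugation, and let $J=ds_r$. We obtain a complex of the form (\ref{eq:complex}). Denote its torsion by $\tau_r(\rho)$, and put
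$$t(\rho,r)=\tau_r(\rho)/v,\qquad v=\tfrac12(rx+y).$$
Recall that $v\ne0$ at such a zero. The function $t$ is invariant under conjugation by $G$, and $t(\bar\rho,\bar r)=\overline{t(\rho,r)}$.

\begin{lem}\label{lem:t1}
At a non-abelian zero of $s_1$, we have $t(\rho,1)=\frac12\tau(Y,\rho)$ for a cell structure on $Y$ independent of $\rho$.
\end{lem}
\begin{proof}
By (\ref{eq:R=1}), $\rho$ is a representation of $\pi_1(Y)$ and $v=x\ne0$. The manifold $Y$ is obtained from $M$ by attaching a $2$--cell along $\alpha$ and one more $3$--cell. Cancel this $3$--cell against the $2$--cell of $\partial M$. The resulting complex has relators $\alpha,w_1,\dots,w_{d-1}$, and its $3$--cell is given by substituting $[g_1,g_2]=\alpha\,(g_1^{-1}\alpha g_1)^{-1}$ in (\ref{eq:identity}). So its cochain complex is obtained from ours by using $\xi=\log(AA')$ in place of $E=A'^0+A^0$.

Writing $A'=A^{-1}\exp\xi$, we find $E=L\xi+O(|\xi|^2)$, where $L\xi=(A^{-1}\xi)^0$. Moreover
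$$\big(A(L\xi)-(L\xi)A\big)A^{-1}A'^{-1}=\xi-A^{-1}\xi A\quad\text{when }A'=A^{-1},$$
and the right side is the derivative of $\alpha\,(g_1^{-1}\alpha g_1)^{-1}$. Hence the two complexes differ by applying $L$ to the first summand in degree $2$. If $A$ is diagonal with eigenvalues $c^{\pm1}$, then $L$ has eigenvalues $c$, $c^{-1}$ and $\frac12(c+c^{-1})$. By continuity, $\det L=x/2$ for all $A$. So $\tau_1(\rho)=\frac x2\tau(Y,\rho)$.
\end{proof}

By Lemma~\ref{lem:Seifert}, these values are nonzero and real, with a common sign. After replacing $t$ by $-t$ if necessary, we assume that they are positive.

Next we divide by conjugation. Some care is needed, since $C$ may pass through reducible characters. Regard $X(M)$ as a subset of the character variety $X(F_d)$.

\begin{lem}\label{lem:model}
Let $\chi$ be the character of a point of $\widetilde C$ over $r_0\in\C^*$. There are a neighborhood $O$ of $\chi$ in $X(F_d)$ and an invariant open set of non-abelian elements of $G^d$, with quotient $\mathcal N$ under conjugation, such that:
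\begin{enumerate}
\item $\mathcal N$ is a complex manifold of dimension $3d-3$, and the character map $\mathcal N\to O$ is proper, and biholomorphic over the irreducible characters;
\item every holomorphic disk in $O$ whose generic point is irreducible lifts to $\mathcal N$;
\item the zeros of $s_{r_0}$ in $\mathcal N$ over $\chi$ form a connected set.
\end{enumerate}
\end{lem}
\begin{proof}
If $\chi$ is irreducible, take $\mathcal N=O$ to be a small neighborhood of $\chi$.

If $\chi$ is reducible, then $\mu=g_2g_1^{-1}$ has distinct eigenvalues $m_0^{\pm1}$. For characters close to $\chi$, conjugate so that $\rho(\mu)$ is diagonal with upper left entry $m$ close to $m_0$. Let $p_i$ and $q_i$ be the upper right and lower left entries of $\rho(g_i)$. The remaining freedom is the action $(p,q)\mapsto(\zeta p,\zeta^{-1}q)$ of $\C^*$. Let $\mathcal N$ be the quotient of the set $\{p\ne0\}$. The action on this set is free and proper, its elements are non-abelian, and it contains all the irreducible ones.

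The projection $\Pi=(\rho(\mu)-m^{-1}I)/(m-m^{-1})$ shows that the diagonal entries of $\rho(g_i)$, and the products
$$p_iq_j=\tr\big(\Pi\rho(g_i)(I-\Pi)\rho(g_j)\big),$$
are holomorphic functions of the character. If we normalize $|p|=1$, they bound $q$. This proves properness.

Along a disk as in (2), choose $j$ such that the vector $(p_iq_j)_i$ is not identically zero. Dividing out its zeros gives a nowhere vanishing holomorphic choice of $p$. The products $p_iq_l$ then determine $q$ holomorphically.

Over $\chi$ we have $q=0$, and the diagonal entries are fixed. The remaining equations are linear in $p$, so the set in (3) is a projective space.
\end{proof}

By (2), the branch of $\widetilde C$ at a point $P$ over $\C^*$ lifts to a holomorphic family of non-abelian zeros of $s_r$, with $r=R$. Write $\rho_P$ for the member at $P$. In this way $t$ becomes a holomorphic function on $R^{-1}(\C^*)\subset\widetilde C$. It satisfies $t(\bar P)=\overline{t(P)}$, since this holds at the irreducible characters, which are dense.

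Near the zeros of $s_r$, the spaces $\ker B$ descend to a holomorphic bundle $\mathcal E$ of rank $3d-3$ over an open subset of $\mathcal N\times\C^*$, and $s$ descends to a section of $\mathcal E$. The invariant volume form on $\g$ gives a volume form on $\mathcal N$ and a trivialization of $\det\mathcal E$. With respect to these, $\det ds_r=\pm\tau_r$ at each zero, with a fixed sign.

\begin{lem}\label{lem:smooth}
If $R(P)\in\C^*$ and $t(P)\ne0$, then $R$ is unramified at $P$. No other point of $\widetilde C$ over $R(P)$ lifts to the same point of $\mathcal N$.
\end{lem}
\begin{proof}
The zero $\rho_P$ is nondegenerate. By the implicit function theorem, the zero set of $s$ near $(\rho_P,R(P))$ is the graph of a holomorphic function of $r$. The map from $\widetilde C$ to characters is injective outside a finite set. So exactly one branch of $\widetilde C$ maps to this graph, and it does so with degree one.
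\end{proof}

\begin{lem}\label{lem:bounded}
Let $r_0\in\C^*$. The sum $\sum_{R(P)=r}1/t(P)$ is bounded as $r\to r_0$ through values for which $t$ has no zero over $r$.
\end{lem}
\begin{proof}
For $r$ near $r_0$, each point over $r$ is close to a point over $r_0$. So it is enough to bound the part of the sum coming from characters near the character $\chi$ of one point over $r_0$.

Take $\mathcal N\to O$ from Lemma~\ref{lem:model}. Only finitely many irreducible characters have $R=r_0$. Also, only finitely many reducible characters come from non-abelian representations, and each of them determines $R$. After shrinking $O$, all zeros of $s_{r_0}$ in $\mathcal N$ therefore lie over $\chi$, and they form a compact set. Choose a compact neighborhood $U$ of this set, with smooth boundary, on which $\mathcal E$ is defined for $r$ near $r_0$.

For $r\ne r_0$ near $r_0$, the zeros of $s_r$ in $U$ are irreducible, so their characters lie on $C$. By properness and Lemma~\ref{lem:smooth}, they correspond bijectively to the points over $r$ with character near $\chi$, and they are nondegenerate. Apply Lemma~\ref{lem:residue}, with $\psi$ equal to $v$ times the product of the volume form and the trivialization of $\det\mathcal E$.
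\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Real}]
Let $\mathcal I$ be the set of $r>0$ such that every point $P$ over $r$ is real and has $t(P)>0$. By Lemma~\ref{lem:smooth}, $R$ is unramified over $\mathcal I$. It follows that $\mathcal I$ is open.

We claim that $1\in\mathcal I$. Let $R(P)=1$. By Lemmas~\ref{lem:Seifert} and~\ref{lem:t1}, $t(P)>0$ and the character $\chi$ of $P$ is real. So $\bar P$ also has character $\chi$. The same lemmas show that all zeros of $s_1$ in $\mathcal N$ over $\chi$ are nondegenerate, and hence isolated. By Lemma~\ref{lem:model}(3) there is only one. Thus $\bar P=P$ by Lemma~\ref{lem:smooth}.

Now let $r_0>0$ be in the closure of $\mathcal I$, and let $r\to r_0$ in $\mathcal I$. All terms of the sum in Lemma~\ref{lem:bounded} are positive, so each of them is bounded. Since $R$ is an open map, any point $P$ over $r_0$ is a limit of points over such $r$. These points are real, and $t$ is bounded below on them by a positive constant. Hence $P$ is real and $t(P)>0$. So $\mathcal I$ is closed in $(0,\infty)$, and $\mathcal I=(0,\infty)$.

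Multiplying representations by the nontrivial homomorphism $\pi_1(M)\to\{\pm1\}$ changes the sign of exactly one of $A$ and $A'$. This gives an automorphism of $\widetilde C$ which commutes with conjugation and sends $R$ to $-R$. So the points over $(-\infty,0)$ are also real. By continuity, so are the points over $0$ and $\infty$.

Finally, suppose that $R$ has local degree $e$ at a point over $\R\cup\{\infty\}$. Near that point, $R^{-1}(\R\cup\{\infty\})$ is a union of $e$ crossing arcs. It is contained in the fixed set of an antiholomorphic involution, which is a $1$--manifold. Therefore $e=1$.
\end{proof}

\end{document}
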